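\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title{On mean-field tours and matchings at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Gibbs measures at temperature $T$ on the perfect matchings and on the Hamilton cycles of a complete graph with i.i.d.\ exponential edge lengths. We show that the limiting free energy is $\ell-aT^3+o(T^3)$ as $T\to0$, where $\ell$ is the optimal length per vertex, $a=\zeta(3)/18$ for matchings and $a=13\zeta(3)/81$ for tours. The mean fraction of edges in which a sample differs from the optimal solution is of order $T$. This answers, in the negative, a question of Aldous and Percus, who proposed the order $T^{2/3}$. It also follows that the number of tours within $\eps n$ of the optimal length is $\exp\{((13\zeta(3)/12)^{1/3}+o(1))\,\eps^{2/3}n\}$, as $n\to\infty$ and then $\eps\to0$.
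\end{abstract}

\section{Introduction}

In \cite{CJ}, Collevecchio and Jung considered complete graphs with i.i.d.\ conductances whose sum at a vertex is asymptotically infinitely divisible. Building on \cite{AS,BCC}, they replace the graph by a Poisson Weighted Infinite Tree (PWIT). They then control recursions on this tree through involution invariance and through the largest conductances at each vertex. If the edges of the complete graph have i.i.d.\ lengths $\xi_e$, then the Boltzmann factors $e^{-\xi_e/T}$ are conductances of this kind. Summing their products over perfect matchings, or over Hamilton cycles, gives the partition functions of the mean-field minimum matching and travelling salesman problems.

These two models go back to M\'ezard and Parisi \cite{MP85,MP86a,MP86b}. At zero temperature the predicted optimal lengths were confirmed by Aldous \cite{Al92,Al01} and W\"astlund \cite{W10,W12}. At positive temperature, the bipartite matching problem was treated by Talagrand \cite{Ta} for large $T$, and its free energy is the subject of a recent preprint of Shkrob \cite{Sh}. Our concern is the way in which the Gibbs measure leaves the ground state.

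Aldous and Percus \cite{AP} predicted that changing a fraction $\delta$ of the edges of the optimal solution costs at least an amount $\eps\asymp\delta^3$ per vertex. They compared this with analytical and numerical studies of the travelling salesman problem by M\'ezard and Parisi and by Sourlas \cite{So}. Those studies had suggested that a Gibbs sample has excess length of order $T^2$, and that two samples differ in a fraction of order $T$ of their edges. To reconcile the exponents, Aldous and Percus proposed that a sample might lie at distance $\delta\sim T^{2/3}$ from the optimum, and they left this as an open question.

In this work we show that the distance is of order $T$, and that the excess length is of order $T^3$ rather than $T^2$. The free energy does contain two terms of order $T^2$, one from vertices and one from edges, but they cancel. The next term comes from vertices at which three competing edges are nearly tied, and we compute it in closed form. This gives sharp asymptotics for the energy, the entropy and the number of near-optimal solutions. To our knowledge none of these low-temperature asymptotics has been proved before. Throughout, $n$ tends to infinity first and $T$ tends to zero afterwards.

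Section \ref{sec:model} describes the model and its cavity equation. Section \ref{sec:free} expresses the limiting free energy through a solution of that equation. The main results are stated and proved in Section \ref{sec:low}.

\section{The Model}\label{sec:model}

Give the edges of the complete graph $K_n$ independent exponential lengths $\xi_e$ with mean $n$. We treat two cases together, indexed by the degree $b\in\{1,2\}$. If $b=1$, then $n$ is even and $\cS_n$ is the set of perfect matchings. If $b=2$, then $\cS_n$ is the set of Hamilton cycles. Write $\xi(\sigma)=\sum_{e\in\sigma}\xi_e$, let $\sigma^*$ be the minimizer over $\cS_n$, and let $L_n=\xi(\sigma^*)$. It is known \cite{W10,W12} that
\begin{equation}\label{ell}
L_n/n\to\ell\quad\text{in probability},
\end{equation}
where $\ell=\pi^2/12$ for $b=1$ and $\ell=2.0415\ldots$ for $b=2$. For $T>0$ set
\[
Z_n(T)=\sum_{\sigma\in\cS_n}e^{-\xi(\sigma)/T},\qquad f_n(T)=-\frac Tn\log Z_n(T).
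\]
The Gibbs measure gives $\sigma$ the probability $e^{-\xi(\sigma)/T}/Z_n(T)$, and $\langle\cdot\rangle$ denotes its expectation. The function $f_n$ is concave, $s_n(T)=-f_n'(T)$ is the Gibbs entropy divided by $n$, and
\begin{equation}\label{thermo}
\langle\xi(\sigma)\rangle/n=f_n(T)+Ts_n(T).
\end{equation}
In the language of \cite{CJ}, the conductances $e^{-\xi_e/T}$ have L\'evy measure $T\,dx/x$ on $(0,1)$.

We write w.h.p.\ for ``with probability tending to one as $n\to\infty$''. The letters $c,C$ denote positive absolute constants which may change from line to line.

\subsection{The PWIT and the cavity equation}

In the PWIT, the lengths of the edges from each vertex to its children form an independent rate one Poisson process on $(0,\infty)$. It is the local weak limit of $(K_n,\xi)$; see \cite{AS}. Let $o$ be its root. A random marking of the PWIT is \emph{invariant} if
\begin{equation}\label{mtp}
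\E\sum_{v\sim o}g(o,v)=\E\sum_{v\sim o}g(v,o)
\end{equation}
for every nonnegative function $g$ of the marked tree with a distinguished oriented edge. Local weak limits of marked finite graphs are invariant.

Let $\eta=(\eta_1\le\eta_2\le\cdots)$ be a family of at least $b$ real numbers for which the weights $w_i=e^{-\eta_i/T}$ are summable. Let $e_k(\eta)$ be the $k$th elementary symmetric function of the $w_i$, and put
\[
h(\eta)=T\log\frac{e_{b-1}(\eta)}{e_b(\eta)}.
\]

\begin{lem}\label{lem:h}
The function $h$ is strictly increasing in each $\eta_i$. Let $S=\sum_{i>b}w_i/w_b$, and let $p=0$ if $b=1$ and $p=w_2/w_1$ if $b=2$. Then
\[
-T\log(1+S)\le h(\eta)-\eta_b\le T\log(1+p).
\]
\end{lem}

\begin{proof}
This is clear for $b=1$. For $b=2$, the derivative of $e_2/e_1$ in $w_i$ has the sign of $\tilde e_1^2-\tilde e_2>0$, where the tilde means that $w_i$ is omitted. Discarding all points after the second gives the upper bound. The lower bound follows from $e_2\le e_1\sum_{i\ge2}w_i$.
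\end{proof}

Let $X,X',X_1,X_2,\ldots$ be independent with law $\mu$, where $\E X_+<\infty$. We associate to $\mu$ the functions
\[
G(x)=\P(X>x),\qquad \lambda(x)=G(-x),\qquad \Lambda(x)=\int_{-\infty}^x\lambda=\E(x+X)_+ .
\]
If $(\xi_i)$ is an independent rate one Poisson process on $(0,\infty)$, then the points $\xi_i-X_i$ form a Poisson process $\eta$ with intensity $\lambda\le1$. The \emph{cavity equation} and the \emph{Bethe functional} are
\begin{gather}
X\overset{d}{=}h(\eta),\label{rde}\\
\Phi_T(\mu)=-T\,\E\log e_b(\eta)+\frac T2\int_0^\infty\E\log\big(1+e^{(X+X'-s)/T}\big)\,ds.\label{bethe}
\end{gather}
We call $\mu$ \emph{tame} if $\P(|X|>x)\le Ce^{-cx}$ for all $x\ge0$, with absolute constants. In that case $\Lambda(x)\ge x-C$, and $\lambda(-x)+\Lambda(-x)\le Ce^{-cx}$ for $x\ge0$.

\subsection{Zero temperature}

For $u\ge0$ let
\[
q_k(u)=e^{-u}\frac{u^k}{k!},\qquad Q(u)=\sum_{k<b}q_k(u),\qquad R(u)=\int_0^uQ,
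\]
with $q_{-1}=0$. Then $R(\infty)=b$ and $|Q'|=q_{b-1}\le Q$. We have $\P(\eta_b>x)=Q(\Lambda(x))$, and $R(\Lambda(x))$ is the mean number of $k\le b$ with $\eta_k\le x$. At $T=0$ the cavity equation becomes $X\overset d=\eta_b$, and the Bethe functional becomes
\begin{equation}\label{bethe0}
\begin{split}
\Phi_0(\mu)&=\E(\eta_1+\dots+\eta_b)+\tfrac14\E(X+X')_+^2\\
&=\int\big(b\1_{x>0}-R(\Lambda(x))\big)\,dx+\tfrac12\int\Lambda G.
\end{split}
\end{equation}

We recall the solution from \cite{PW}. Solve $u'=Q(v)$, $v'=-Q(u)$ with $u(0)=v(0)=R^{-1}(b/2)$. The quantity $R(u)+R(v)=b$ is conserved, so $u$ and $v$ stay positive, and $v(x)=u(-x)$ by uniqueness. Hence $\Lambda_0=u$ satisfies
\begin{equation}\label{zero}
\Lambda_0'(x)=Q(\Lambda_0(-x)),\qquad R(\Lambda_0(x))+R(\Lambda_0(-x))=b.
\end{equation}
It grows linearly at $+\infty$ and decays exponentially at $-\infty$. Thus $G_0=Q(\Lambda_0)$ is the tail of a tame law $\mu_0$ which solves $X\overset d=\eta_b$. The function $\lambda_0=\Lambda_0'$ is smooth with bounded derivatives. For $b=1$ one has $\Lambda_0(x)=\log(1+e^x)$. By \eqref{zero}, the first integral in \eqref{bethe0} vanishes at $\mu_0$. So, for independent $X_0,X_0'$ with law $\mu_0$,
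\begin{equation}\label{phi0}
\Phi_0(\mu_0)=\tfrac14\E(X_0+X_0')_+^2 .
\end{equation}

\section{The limiting free energy}\label{sec:free}

\begin{thm}[Bethe formula]\label{thm:bethe}
For every $T>0$, $f_n(T)$ converges in probability to a constant $f(T)$. There is $T_0>0$ such that, for every $T\le T_0$, equation \eqref{rde} has a tame solution $\mu_T$ with $f(T)=\Phi_T(\mu_T)$.
\end{thm}

The proof assembles known techniques. The dilution is that of W\"astlund \cite{W12}, the uniqueness argument is that of Salez \cite{Sa}, and the computation of increments follows \cite{ASS}. The patching uses the rotations of P\'osa \cite{Po}, as in \cite{Fr,W10}.

\subsection{A diluted model}

Fix a large $\theta$ and put $K=4\theta$. Keep only the edges with $\xi_e\le K$, and attach to each vertex $b$ half-edges of length $\theta$. A \emph{configuration} is a set of edges and half-edges which covers every vertex exactly $b$ times. Its weight is $e^{-\text{length}/T}$, and $Z_n^\theta(T)$ is the sum of the weights.

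Let $\eta^\theta$ consist of the points $\xi_i-X_i$ with $\xi_i\le K$, which we call \emph{true}, together with $b$ copies of $\theta$. Define $\Phi_T^\theta$ by \eqref{bethe}, with $\eta^\theta$ in place of $\eta$ and with the integral restricted to $[0,K]$.

\begin{lem}\label{lem:dilute}
There is a law $\mu^\theta$ on $(-\infty,\theta+T\log b]$ such that $X\overset d=h(\eta^\theta)$ and $-\frac Tn\log Z_n^\theta(T)\to\Phi_T^\theta(\mu^\theta)$ in probability.
\end{lem}

\begin{proof}
For a finite graph $\cG$ with half-edges as above, let $Z(\cG;A)$ be the partition function when the vertices of $A$ are covered only $b-1$ times, and let $Z(\cG)=Z(\cG;\emptyset)$. If $\cG$ is a tree with root $v$, define $X_v$ by $e^{X_v/T}=Z(\cG;\{v\})/Z(\cG)$. Decomposing at $v$ gives $X_v=h(\eta^\theta)$, where the $X_i$ are the values of the subtrees at the children of $v$.

\emph{Uniqueness on the tree.} On the PWIT restricted to lengths at most $K$, start from $X^{(0)}\equiv-\infty$ and iterate this recursion. Then $X^{(1)}\equiv\theta+T\log b$. By monotonicity, the even iterates increase to a limit $X^-$ and the odd iterates decrease to a limit $X^+\ge X^-$. Moreover $X^\pm=h(\eta^{\mp})$, where $\eta^\pm$ is the family $\eta^\theta$ built from the values $X_i^\pm$.

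Choose $b$ points of a family $\eta^\theta$ with probability proportional to the product of their weights, and let $N(\eta^\theta)$ be the mean number of true points chosen. The point $\eta_i$ is chosen with probability $\varsigma(h(\eta^\theta\setminus\eta_i)-\eta_i)$, where $\varsigma(x)=1/(1+e^{-x/T})$. By the Mecke formula, both $\E N(\eta^+)$ and $\E N(\eta^-)$ equal
\[
\int_0^K\E\,\varsigma(X^-+\tilde X^+-s)\,ds,
\]
where $\tilde X^+$ is an independent copy of $X^+$. On the other hand, $N=b-b\,\varsigma(h(\eta^\theta\setminus\theta)-\theta)$, where one copy of $\theta$ is removed. This is strictly decreasing in each true point. Hence $X^+=X^-$ a.s., and we let $\mu^\theta$ be the common law.

\emph{Factorization.} Let $\cG_{n,m}$ be the multigraph on $n$ vertices in which each pair receives edges according to a Poisson process of rate $1/m$ on $[0,K]$. Take $m\in\{n,n+1\}$ and $k$ uniform vertices $u_1,\ldots,u_k$. Their neighbourhoods of radius $r$ are w.h.p.\ disjoint trees, and converge in law to independent copies of the first $r$ generations of the truncated PWIT.

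Fix the part of a configuration outside these trees. The remaining sum factorizes over the trees, and each factor is computed by the recursion from boundary values in $[-\infty,\theta+T\log b]$. The resulting value at $u_i$ lies between $X^{(r)}$ and $X^{(r+1)}$. Summing over the outside part, and letting $n$ and then $r$ tend to infinity, we obtain, jointly over $A\subset\{1,\ldots,k\}$,
\begin{equation}\label{factor}
\frac{Z(\cG_{n,m};\{u_i:i\in A\})}{Z(\cG_{n,m})}\Longrightarrow\prod_{i\in A}e^{X_i/T},
\end{equation}
with $X_i$ i.i.d.\ of law $\mu^\theta$.

\emph{Increments.} Adding an edge multiplies $Z$ by a factor in $[1,1+b^2e^{2\theta/T}]$, since each of its ends can be covered by a half-edge instead. One obtains $\cG_{n+1,n+1}$ from $\cG_{n,n+1}$ by adding a vertex with a Poisson number of edges, of mean $K+o(1)$. One obtains $\cG_{n,n}$ from $\cG_{n,n+1}$ by adding a Poisson number of edges, of mean $K/2+o(1)$. By \eqref{factor} and uniform integrability,
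\[
\E\log Z(\cG_{n+1,n+1})-\E\log Z(\cG_{n,n})\to-\Phi^\theta_T(\mu^\theta)/T.
\]
The Efron--Stein inequality shows that $\log Z(\cG_{n,n})$ has variance $O(n)$. Finally, our diluted graph is obtained from $\cG_{n,n}$ by keeping the shortest of each set of parallel edges, which removes $O(1)$ edges in mean.
\end{proof}

\begin{lem}\label{lem:tame}
There is $T_0>0$ such that $\mu^\theta$ is tame for all $T\le T_0$ and $\theta\ge1$. If $T\le T_0$ and $\mu^\theta\Rightarrow\mu$ along a sequence $\theta\to\infty$, then $\mu$ solves \eqref{rde} and $\Phi_T^\theta(\mu^\theta)\to\Phi_T(\mu)$.
\end{lem}

\begin{proof}
Let $T\le1$, let $X=h(\eta^\theta)$, and let $Y$ be the $b$th smallest point of $\eta^\theta$. Since $X\le\theta+1$, the cutoff $K$ does not affect the points below $\theta$. Therefore $\P(Y>x)=Q(\Lambda(x))\1_{x<\theta}$. Given $Y$, the true points above $Y$ form a Poisson process of intensity at most $1$, so $\E[S\mid Y]\le T+b$. Lemma \ref{lem:h} gives
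\begin{equation}\label{XY}
X\le Y+T\log2,\qquad \P(X<Y-s\mid Y)\le4e^{-s/T}.
\end{equation}
Put $\Delta=G-Q(\Lambda)$. Then $\int_{-\theta}^\theta|\Delta|\le\E|X-Y|\le CT$. Since $\Lambda'(x)=G(-x)$,
\begin{equation}\label{conserved}
\frac d{dx}\big[R(\Lambda(x))+R(\Lambda(-x))\big]=Q(\Lambda(x))\Delta(-x)-Q(\Lambda(-x))\Delta(x).
\end{equation}
Integrating over $[0,\theta]$ and using $\Lambda(-\theta)\le T$, we find $2R(\Lambda(0))\le b+CT$. For small $T$ this gives $\Lambda(0)\le C$, and then $G(-1)\ge\frac12Q(\Lambda(0))\ge c$ by \eqref{XY}.

It follows that $\Lambda(x)\ge c(x-1)$, so $Y$ and $X$ have exponential upper tails. In turn, $\P(Y\le-x)\le\Lambda(-x)=\int_x^\infty G\le Ce^{-cx}$ for $x\ge0$. With \eqref{XY}, this proves tameness.

Now let $\mu^\theta\Rightarrow\mu$. For every $A$, the intensities of the true points converge in $L^1(-\infty,A]$. The points beyond $A$ have mean total weight at most $Te^{-A/T}+be^{-\theta/T}$. Hence $(e_{b-1}(\eta^\theta),e_b(\eta^\theta))$ converges in law to $(e_{b-1}(\eta),e_b(\eta))$, and $\mu$ solves \eqref{rde}. The bounds $w_b^b\le e_b\le w_1^b(b+S)^b$ and tameness give the uniform integrability needed for the first term of \eqref{bethe}. The second term is the mean of a function bounded by $C(1+(X+X')_+^2)$, so it converges too.
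\end{proof}

\subsection{Patching}

Call $F\subset K_n$ a \emph{partial solution with defect $m$} if it is a matching with $m$ uncovered vertices ($b=1$), or a spanning union of $m$ disjoint paths, where single vertices count as paths ($b=2$). Its \emph{ends} are the vertices of degree less than $b$.

\begin{lem}\label{lem:patch}
Let $\gamma>0$ be small enough, and let $F$ be a fixed partial solution with defect at most $\gamma n$. Let $\chi_e$ be i.i.d.\ exponential with mean $n$. With probability $1-o(1)$, uniformly in $F$, there is $\sigma\in\cS_n$ such that $|\sigma\setminus F|$ and $\chi(\sigma\setminus F)$ are both at most $\gamma^{1/3}n$.
\end{lem}

\begin{proof}
Write $\chi_{uv}=\min(\chi_{u\to v},\chi_{v\to u},\chi'_{uv})$ with independent exponentials of mean $3n$. Let $\Gamma$ join each $u$ to the $20$ vertices $v$ with smallest $\chi_{u\to v}$, and let $\Gamma'$ consist of the $n$ edges with smallest $\chi'$. W.h.p.\ $\sum_{e\in\Gamma\cup\Gamma'}\chi_e^2\le Cn$. For a small constant $c_0$,
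\[
\sum_{1\le s\le c_0n}\binom ns\binom n{14s}\Big(\frac{14s}{n-1}\Big)^{20s}=o(1).
\]
So w.h.p.\ every set $A$ with $|A|\le c_0n$ has $|N_\Gamma(A)|\ge14|A|$, where $N_\Gamma(A)$ is the set of vertices adjacent in $\Gamma$ to a vertex of $A$. Assume this.

Let $F$ have defect $m\ge1$, and fix an end $x_0$. Call another end $x$ \emph{free} if adding $x_0x$ lowers the defect or closes a Hamilton cycle. There are at least $m/2$ free ends. Let $x$ be a free end and let $xy\in\Gamma$ be an unused edge, with $y$ not an end. A \emph{rotation} adds $xy$ and deletes an edge $yy'$. For $b=2$ we delete the edge towards $x$ if $y$ is on the path of $x$, the edge away from $x_0$ if $y$ is on the path of $x_0$, and either edge otherwise. The defect is unchanged, $x_0$ remains an end, and $y'$ becomes a free end.

Let $A_j$ be the set of free ends obtainable by at most $j$ rotations. Suppose that $y\in N_\Gamma(A_j)$ is not an end of $F$ and is not in $A_j\cup N_F(A_j)$. Every deleted edge has an endpoint in $A_j$, so the edges of $F$ at $y$ are never deleted in such rotations. We may therefore rotate at $y$, and $y\in N_F(A_{j+1})$. This shows that
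\[
|N_\Gamma(A_j)|\le3|A_{j+1}|+2m\le7|A_{j+1}|.
\]
Thus $|A_j|$ at least doubles until it exceeds $c_0n$, which happens within $k_m=\lceil\log_2(2n/m)\rceil$ steps. Now repeat the argument with each $x\in A_{k_m}$ in the role of $x_0$. We obtain at least $c_0^2n^2/2$ pairs, each of which lowers the defect or closes a Hamilton cycle when it is added after at most $2k_m$ rotations.

Reveal the edges of $\Gamma'$ in increasing order of $\chi'$. Each is uniform among the pairs not yet seen, so with conditional probability at least $c_0^2/2$ it is such a pair for the current partial solution. When it is, we perform the rotations and add it. If $\gamma<c_0^2/4$, then w.h.p.\ we reach some $\sigma\in\cS_n$. The number of new edges is at most $\sum_{m\le\gamma n}(2k_m+1)\le C\gamma\log(1/\gamma)\,n$. By Cauchy--Schwarz their total length is at most $C\sqrt{\gamma\log(1/\gamma)}\,n$.
\end{proof}

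\subsection{Proof of Theorem \ref{thm:bethe}}

Let $\psi_\theta(T)=\lim_n n^{-1}\log Z_n^\theta(T)$, and write $o_\theta(1)$ for a constant which tends to $0$ as $\theta\to\infty$. Replacing every edge longer than $K$ by two half-edges gives
\[
Z_n(T)\le Z_n^\theta(T)\prod_{e:\,\xi_e>K}\big(1+e^{-(\xi_e-2\theta)/T}\big).
\]
By the law of large numbers, w.h.p.
\begin{equation}\label{upper}
n^{-1}\log Z_n(T)\le\psi_\theta(T)+o_\theta(1).
\end{equation}
In particular $\psi_\theta(T)\ge-\ell/T-o_\theta(1)$, by \eqref{ell}.

The configurations with at least $\gamma n$ half-edges have total weight at most
\[
2^{bn}e^{-\theta\gamma n/T}\prod_e(1+e^{-\xi_e/T})\le e^{(2+T-\theta\gamma/T)n}\quad\text{w.h.p.}
\]
Taking $\gamma=0$, we see that the $\psi_\theta$ are locally uniformly bounded. They are convex in $1/T$, hence equicontinuous. Taking $\gamma=\theta^{-1/2}$, which we keep from now on, we see that for large $\theta$ the configurations with fewer than $\gamma n$ half-edges carry at least half of $Z_n^\theta$, w.h.p.

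Fix $s\in(0,1)$ and write $\xi=\min(\xi'/(1-s),\chi/s)$, where $\xi'$ and $\chi$ are independent copies of $\xi$. Consider the diluted model for $\xi'$ at temperature $(1-s)T$. Let $B$ be the edge set of a configuration with fewer than $\gamma n$ half-edges. The diluted graph has $O(1)$ cycles of each fixed length in mean, so w.h.p.\ every such $B$ has $o(n)$ cycles. Deleting one edge from each cycle gives a partial solution with defect at most $\gamma n$.

By Lemma \ref{lem:patch} and Fubini's theorem, w.h.p.\ a set of configurations carrying a quarter of the total weight can be patched. Each of them yields $\sigma\in\cS_n$ with
\[
\xi(\sigma)\le\frac{\xi'(B)}{1-s}+\frac{\gamma^{1/3}n}s,\qquad |B\setminus\sigma|\le|\sigma\setminus B|\le\gamma^{1/3}n.
\]
The diluted graph has at most $Kn$ edges w.h.p. Hence a given $\sigma$ arises from at most $\exp(C\gamma^{1/3}n\log\theta)=e^{o_\theta(1)n}$ configurations. Therefore, w.h.p.,
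\[
n^{-1}\log Z_n(T)\ge\psi_\theta((1-s)T)-o_\theta(1).
\]
Let $\theta\to\infty$ and then $s\to0$, and compare with \eqref{upper}. By equicontinuity, $\psi_\theta(T)$ converges, and $n^{-1}\log Z_n(T)$ has the same limit in probability. Lemmas \ref{lem:dilute} and \ref{lem:tame} identify this limit for $T\le T_0$. \qed

\section{Low temperature}\label{sec:low}

Define
\[
a=\frac{\zeta(3)}6\int_0^\infty Q(u)^3\,du=
\begin{cases}\zeta(3)/18,&b=1,\\ 13\,\zeta(3)/81,&b=2.\end{cases}
\]
Let $N_n(\eps)$ be the number of $\sigma\in\cS_n$ with $\xi(\sigma)\le L_n+\eps n$. Our main results are the following.

\begin{thm}[Free energy near the ground state]\label{thm:free}
As $T\to0$, $f(T)=\ell-aT^3+o(T^3)$.
\end{thm}

\begin{thm}[Energy, entropy and the number of near-optimal solutions]\label{thm:count}
Let $\alpha>0$. For all sufficiently small $T>0$ and $\eps>0$, w.h.p.
\[
\Big|\frac{\langle\xi(\sigma)\rangle-L_n}{nT^3}-2a\Big|\le\alpha,\qquad
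\Big|\frac{s_n(T)}{T^2}-3a\Big|\le\alpha,\qquad
\Big|\frac{\log N_n(\eps)}{n\eps^{2/3}}-3\Big(\frac a4\Big)^{1/3}\Big|\le\alpha .
\]
\end{thm}

\begin{thm}[Distance from the ground state]\label{thm:dist}
Let $\sigma,\sigma'$ be independent samples from the Gibbs measure. For all sufficiently small $T>0$ and all sufficiently large $n$,
\[
cT\le\frac1n\E\big\langle|\sigma\setminus\sigma^*|\big\rangle\le CT,\qquad
cT\le\frac1n\E\big\langle|\sigma\setminus\sigma'|\big\rangle\le CT.
\]
\end{thm}

\noindent{\bf Remarks:}
\begin{enumerate}
\item The constant $3(a/4)^{1/3}$ equals $(3\zeta(3)/8)^{1/3}$ for matchings and $(13\zeta(3)/12)^{1/3}$ for tours.
\item Theorem \ref{thm:dist} rules out the exponent $2/3$ proposed in \cite{AP}. With Theorem \ref{thm:count}, it also removes the apparent contradiction noted there: the excess length of a Gibbs sample is of the order of the cube of its distance from the optimum.
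\item We treat only exponential lengths, that is, pseudo-dimension one in the terminology of \cite{AP}. We do not determine the constants in Theorem \ref{thm:dist}.
\end{enumerate}

\subsection{Stability of the cavity equation}

By Lemma \ref{lem:h}, the values $h(\eta)$ and $\eta_b$ differ by $O(T)$. They do so only when two points are nearly tied, and this gains a second factor of $T$.

\begin{lem}\label{lem:stab}
For small $T$, the functions associated with $\mu_T$ satisfy
\begin{equation}\label{close}
|\lambda(x)-\lambda_0(x)|\le CT^2e^{-c|x|},\qquad |\Lambda(x)-\Lambda_0(x)|\le CT^2\min(1,e^{cx}).
\end{equation}
\end{lem}

\begin{proof}
We first bound $\Delta(x)=G(x)-Q(\Lambda(x))=\P(h(\eta)>x)-\P(\eta_b>x)$. By tameness, the density of $\eta_b$ at $y$ is at most $Ce^{-c|y|}$. Given $\eta_b$, the sum $S$ is stochastically dominated by $S^*=\sum_ie^{-\xi_i/T}$, which has mean $T$. By Lemma \ref{lem:h},
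\begin{align*}
\P(h(\eta)\le x<\eta_b)&\le CT\int_0^\infty e^{-c|x+Ts|}\,\P(\log(1+S^*)\ge s)\,ds\\
&\le CTe^{-c|x|}\,\E S^*=CT^2e^{-c|x|},
\end{align*}
where we used $e^{cTs}\le e^s$. The event $\{\eta_b\le x<h(\eta)\}$ is empty for $b=1$. For $b=2$ it requires $x-T\log(1+e^{-g/T})<\eta_2\le x$, where $g=\eta_2-\eta_1$. The joint density of $(\eta_2,g)$ is at most $\lambda(\eta_2)e^{-\Lambda(\eta_2)}\le Ce^{-c|\eta_2|}$. Integrating over $g$ gives the same bound as before. Hence
\[
|\Delta(x)|\le CT^2e^{-c|x|}.
\]

For $x\ge0$ write $u=\Lambda(x)$ and $v=\Lambda(-x)$, and define $u_0,v_0$ from $\Lambda_0$ in the same way. Integrating \eqref{conserved} from $x$ to $\infty$ gives
\[
R(u)+R(v)=b+O(T^2e^{-cx}).
\]
At $x=0$ this yields $|u(0)-u_0(0)|\le CT^2$. Since $|Q'|\le R'$ and $\min(u,u_0)\ge x-C$,
\[
|Q(v)-Q(v_0)|\le|R(v)-R(v_0)|\le Ce^{-cx}\big(|u-u_0|+T^2\big).
\]
Now $u'=Q(v)+\Delta(-x)$ and $u_0'=Q(v_0)$, so $|u'-u_0'|\le Ce^{-cx}(|u-u_0|+T^2)$. Gronwall's inequality gives $|u-u_0|\le CT^2$ on $[0,\infty)$, and then the bound on $\lambda-\lambda_0$ there. On the negative axis we use $\lambda(-x)=Q(u)+\Delta(x)$. The bound on $\Lambda-\Lambda_0$ follows by integration.
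\end{proof}

\subsection{Proof of Theorem \ref{thm:free}}

Let $D=T\log\big(e_b(\eta)/(w_1\cdots w_b)\big)$ and $k(y)=\int_{-\infty}^y\log(1+e^{-|u|})\,du$. Since
\[
T\int_0^\infty\log(1+e^{(y-s)/T})\,ds=\tfrac12y_+^2+T^2k(y/T),
\]
we have the exact decomposition
\begin{equation}\label{split}
\Phi_T(\mu)=\Phi_0(\mu)-\E D+\frac{T^2}2\,\E\,k\Big(\frac{X+X'}T\Big).
\end{equation}
Two constants will appear:
\[
\kappa=\P(X_0+X_0'>0)=\int\lambda_0^2\,q_{b-1}(\Lambda_0),\qquad
J=\int\lambda_0^3\,Q(\Lambda_0)=\int_0^\infty Q(u)^3\,du.
\]
For the last equality, note that $\lambda_0(-x)=Q(\Lambda_0(x))$. Substitute $x\to-x$ and then $u=\Lambda_0(x)$.

\begin{lem}\label{lem:vertex}
For any family of laws satisfying \eqref{close}, as $T\to0$,
\[
\E D=\frac{\pi^2}{12}\kappa T^2+\frac{\zeta(3)}6JT^3+o(T^3).
\]
\end{lem}

\begin{proof}
Let $p$ be as in Lemma \ref{lem:h}, and put
\[
z=\frac{w_{b+1}}{w_b},\qquad p'=\frac{w_{b+2}}{w_{b+1}},\qquad S'=\sum_{i>b+2}\frac{w_i}{w_{b+2}}.
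\]
Expanding $e_b$ gives
\[
\frac{e_b}{w_1\cdots w_b}=1+z+zp+zp'+\rho,\qquad 0\le\rho\le zp'S'+3zpp'(1+S')^2.
\]
Given the earlier points, each gap $\eta_{i+1}-\eta_i$ has density at most $1$. So $p$, $z$, $p'$ and $S'$ each have conditional mean at most $T$, and $S'$ has bounded conditional second moment. Hence $\E\rho+\E[z^2pp']\le CT^3$. Let $\varphi(z,p)=\log(1+zp/(1+z))$. Since $|\log(1+x+y)-\log(1+x)-\log(1+y)|\le xy$ for $x,y\ge0$, we obtain
\begin{equation}\label{cluster}
\E D=T\,\E\log(1+z)+T\,\E\varphi(z,p)+T\,\E\varphi(z,p')+O(T^4).
\end{equation}

\emph{Pairs.} The gap $\eta_{b+1}-\eta_b$ has density
\[
\Psi(s)=\int\lambda(x)\Lambda(x)^{b-1}\lambda(x+s)e^{-\Lambda(x+s)}\,dx .
\]
By \eqref{close}, $\Psi=\Psi_0+O(T^2)$ uniformly on $[0,\infty)$, where $\Psi_0$ is defined from $\lambda_0$. The function $\Psi_0$ has a bounded second derivative, and $\Psi_0(0)=\kappa$. Integrating by parts, with $q_{b-1}'=q_{b-2}-q_{b-1}$ and $q_{b-1}+q_{b-2}=Q$, we get
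\[
\Psi_0'(0)=\int(\lambda_0\lambda_0'-\lambda_0^3)\,q_{b-1}(\Lambda_0)=-\frac J2 .
\]
The integrals of $\log(1+e^{-s})$ and $s\log(1+e^{-s})$ over $(0,\infty)$ are $\pi^2/12$ and $3\zeta(3)/4$. Hence
\[
T\,\E\log(1+z)=\frac{\pi^2}{12}\kappa T^2-\frac38\zeta(3)JT^3+O(T^4).
\]

\emph{Triples.} The joint density of two consecutive gaps is at most $1$. Let $T$ and both gaps tend to $0$. For the gaps between $\eta_b,\eta_{b+1},\eta_{b+2}$ the density tends to $\int\lambda_0^3q_{b-1}(\Lambda_0)$. For $b=2$ and the gaps between $\eta_1,\eta_2,\eta_3$ it tends to $\int\lambda_0^3q_0(\Lambda_0)$. These limits add up to $J$. By dominated convergence, the two terms of \eqref{cluster} which involve $\varphi$ add up to $IJT^3+o(T^3)$, where
\[
I=\int_0^\infty\!\!\int_0^\infty\varphi(e^{-s},e^{-s'})\,ds\,ds'<\infty .
\]
This proves the lemma with $I-\frac38\zeta(3)$ in place of $\zeta(3)/6$.

\emph{The constant.} Since $I$ does not depend on $b$, we may find it from the case $b=1$, $\mu=\mu_0$, in which $J=1/3$. Let $g,g_1,g_2,\ldots$ be independent standard Gumbel variables, centred to have mean zero. Then $\E g^2=\pi^2/6$ and $\E g^3=2\zeta(3)$. By max-stability, $-T\log\sum_iw_i$ is the conditional mean of $\min_i(\eta_i-Tg_i)$ given $\eta$. The displaced points form a Poisson process whose mean number of points below $x$ is $\tilde\Lambda(x)=\E\Lambda_0(x+Tg)$. The derivatives of $\Lambda_0(x)=\log(1+e^x)$ of order two and higher are $O(e^{-|x|})$, so Taylor's formula gives
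\begin{align*}
\E D&=\int\big(e^{-\Lambda_0}-e^{-\tilde\Lambda}\big)\\
&=\frac{\pi^2}{12}T^2\int e^{-\Lambda_0}\Lambda_0''+\frac{\zeta(3)}3T^3\int e^{-\Lambda_0}\Lambda_0'''+O(T^4).
\end{align*}
With $y=\lambda_0(x)$, the last integral is $\int_0^1(1-y)(1-2y)\,dy=1/6$. Hence $\frac13\big(I-\frac38\zeta(3)\big)=\zeta(3)/18$, as required.
\end{proof}

We now take $\mu=\mu_T$ in \eqref{split}. By \eqref{close}, the tails of $X+X'$ and $X_0+X_0'$ differ by $O(T^2)$, uniformly. The latter tail has a bounded second derivative, so its linear term disappears against an even kernel:
\[
\E\,k\Big(\frac{X+X'}T\Big)=\int\log(1+e^{-|u|})\,\P(X+X'>Tu)\,du=\frac{\pi^2}6\kappa+O(T^2).
\]
The terms of order $T^2$ in \eqref{split} therefore cancel.

Next, the form $\int\Lambda_\mu G_\nu$ is symmetric in the laws $\mu$ and $\nu$, because it equals $\frac12\E(X+Y)_+^2$ for independent $X\sim\mu$ and $Y\sim\nu$. Since $G_0=R'(\Lambda_0)$, formula \eqref{bethe0} gives
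\begin{align*}
\Phi_0(\mu_T)-\Phi_0(\mu_0)={}&-\int\big[R(\Lambda)-R(\Lambda_0)-R'(\Lambda_0)(\Lambda-\Lambda_0)\big]\\
&+\frac12\int(\Lambda-\Lambda_0)(G-G_0).
\end{align*}
Both integrals are $O(T^4)$, by \eqref{close} and the exponential decay of $R''$. Together with Theorem \ref{thm:bethe} and Lemma \ref{lem:vertex}, this yields
\[
f(T)=\Phi_0(\mu_0)-aT^3+o(T^3).
\]
Finally, \eqref{thermo} and concavity give $f_n(T)\le L_n/n\le2f_n(T)-f_n(2T)$. Letting $n\to\infty$ and then $T\to0$, we find
\begin{equation}\label{ident}
\Phi_0(\mu_0)=\ell,
\end{equation}
and the theorem follows. \qed

\subsection{Proof of Theorem \ref{thm:count}}

For $s\in(0,1)$, concavity gives
\[
\frac{f_n((1-s)T)-f_n(T)}{sT}\le s_n(T)\le\frac{f_n(T)-f_n((1+s)T)}{sT}.
\]
By Theorem \ref{thm:free}, the limits of both sides are $3aT^2(1+O(s))+o(T^2)$. This proves the statement on the entropy. The statement on the energy follows from \eqref{thermo}.

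Next, $n^{-1}\log\sum_\sigma e^{-(\xi(\sigma)-L_n)/T}$ converges in probability to $\psi(T)=(\ell-f(T))/T=aT^2+o(T^2)$. For fixed $s\in(-1,1)$,
\[
n^{-1}\log\big\langle e^{s(\xi(\sigma)-L_n)/T}\big\rangle\to\psi\Big(\frac T{1-s}\Big)-\psi(T)=aT^2\big(2s+O(s^2)+o(1)\big),
\]
where the last expression is for small $s$ and $T\to0$. Apply Markov's inequality with a small $s$ of each sign. For every $\alpha>0$ and all small $T$ we get
\begin{equation}\label{conc}
\big\langle\1\{|\xi(\sigma)-L_n-2aT^3n|>\alpha T^3n\}\big\rangle\to0\quad\text{in probability}.
\end{equation}

Given $\eps$, choose $T$ with $(2a+\alpha)T^3=\eps$. On one hand $N_n(\eps)\le Z_n(T)e^{(L_n+\eps n)/T}$. On the other hand, \eqref{conc} gives w.h.p.
\[
\tfrac12Z_n(T)\le N_n(\eps)\,e^{-L_n/T-(2a-\alpha)T^2n}.
\]
So, for small $\eps$, w.h.p.\ $n^{-1}\log N_n(\eps)$ lies within $2\alpha T^2$ of $3aT^2$. As $\alpha$ is arbitrary and $3a(2a)^{-2/3}=3(a/4)^{1/3}$, the proof is complete. \qed

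\subsection{Proof of Theorem \ref{thm:dist}}

We use the following tool to convert a bound on length into a bound on distance. It is the inequality predicted in \cite{AP}, and a quantitative form of Aldous' essential uniqueness \cite{Al01}. The construction on the PWIT follows \cite{Al01}. The branching process of nearly tight edges is related to the trees of ``reasonable moves'' in \cite{W12,La}.

\begin{prop}\label{prop:rigid}
For every $\eps\in(0,1)$, w.h.p.\ every $\sigma\in\cS_n$ with $\xi(\sigma)\le L_n+\eps n$ satisfies $|\sigma\setminus\sigma^*|\le C\eps^{1/3}n$.
\end{prop}

\begin{proof}
In this proof $\lambda,\Lambda,G$ refer to $\mu_0$, and $q_k(y)$ stands for $q_k(\Lambda(y))$. Let $\rho=\lambda q_{b-1}$ be the density of $\mu_0$.

\emph{Step 1: potentials.} By Kolmogorov's extension theorem, the oriented edges of the PWIT carry messages $X(v\to w)$ with the following properties. The message $X(v\to w)$ is the $b$th smallest of the numbers
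\[
\eta_v(u)=\xi_{uv}-X(u\to v),\qquad u\sim v,\ u\ne w.
\]
The subtrees at the children of $o$, with their messages towards $o$, are i.i.d.\ and independent of the lengths at $o$, and they send messages of law $\mu_0$. Seen from an edge, the tree consists of two independent such subtrees. So the marking is invariant.

The value $\eta_v(u)$ is among the $b$ smallest at $v$ if and only if $\xi_{uv}<X(u\to v)+X(v\to u)$. These edges therefore form a $b$-regular subgraph $M$. For an invariant subgraph $\sigma$, put $\mathrm{cost}(\sigma)=\frac12\E\sum_{v:\,ov\in\sigma}\xi_{ov}$. By \eqref{phi0} and \eqref{ident},
\[
\mathrm{cost}(M)=\tfrac12\int_0^\infty s\,\P(X_0+X_0'>s)\,ds=\ell .
\]

Colour the tree properly in black and white, using a fair coin. Let $\phi_v$ be the $b$th smallest value of $\eta_v$ if $v$ is white, and the $(b+1)$th smallest if $v$ is black. Direct the edges of $M$ from white to black, and all other edges from black to white. If $uv$ is directed from $u$ to $v$, then $X(v\to u)=\phi_v$, and so
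\[
\xi_{uv}-\phi_u-\phi_v=\eta_u(v)-\phi_u .
\]
This is nonpositive on $M$ and nonnegative off $M$. Let $r(uv)$ be its absolute value.

Let $\sigma$ be a $b$-regular subgraph which is jointly invariant with these marks. In the symmetric difference $\sigma\triangle M$, each vertex has equal in-degree and out-degree, at most $b$. The potentials are integrable and cancel by \eqref{mtp}. Hence
\begin{equation}\label{excess}
\mathrm{cost}(\sigma)-\ell=\E\sum r(ov),
\end{equation}
where the sum is over the edges of $\sigma\triangle M$ directed out of $o$.

\emph{Step 2: long cheap paths are rare.} Fix an integer $k\ge1$, put $t=1/k$, and call an edge \emph{cheap} if $r\le t$. Let $H(v)$ be the supremum of the lengths of cheap directed paths ending at $v$. We claim that
\begin{equation}\label{height}
\P(H(o)\ge2k+1)\le C/k.
\end{equation}

Explore backwards from $o$. Let $v$ be the current vertex, with $\phi_v=x$. If $v$ is white, its in-neighbours are the points above $x$ in the Poisson process of its children, ordered by $\eta_v$. If $v$ is black, they are $b$ independent points from the normalized intensity below $x$. An in-neighbour $u$ sees $v$ at the value $s=\eta_u(v)=\xi_{uv}-x$. Let $\eta_1<\eta_2<\cdots$ be the values of the children of $u$, with $\eta_0=-\infty$. Then:
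\begin{itemize}
\item if $u$ is black, it is an in-neighbour when $\eta_b<s$, and then $\phi_u=\min(s,\eta_{b+1})$;
\item if $u$ is white, it is an in-neighbour when $\eta_b>s$, and then $\phi_u=\max(s,\eta_{b-1})$.
\end{itemize}
In both cases $r(uv)=|s-\phi_u|$. In the first case, given $\phi_u$ and $s$, the $b$ children of $u$ below $\phi_u$ are independent points from the normalized intensity. In the second case, given $\phi_u$ and $s$, the children above $\phi_u$ form a Poisson process with the original intensity. So the description applies again at $u$, and the exploration is a multitype branching process.

The mean densities of the potentials $y$ of the cheap in-neighbours of a white or black vertex with potential $x$ are, respectively,
\begin{align*}
K_\circ(x,y)&=q_b(y)\1_{x+y>0}+\lambda(y)q_b(y)\int_0^t\1_{x+y+r>0}\,dr,\\
K_\bullet(x,y)&=\frac b{\Lambda(x)}\Big(q_{b-1}(y)\1_{x+y>0}+\lambda(y)q_{b-2}(y)\int_0^t\1_{x+y-r>0}\,dr\Big).
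\end{align*}
The potential of the root has density $\pi_\circ=\rho$ if it is white, and $\pi_\bullet=\lambda q_b=\rho\Lambda/b$ if it is black. We have $\int\rho(x)\1_{x+y>0}\,dx=\lambda(y)$, and $\lambda$ is increasing and at most $1$. Also $\rho\le G$, which after integration gives $\lambda\le\Lambda$, and hence $\lambda q_{b-2}\le q_{b-1}$. It follows that
\[
\pi_\circ K_\circ\le(1+t)\pi_\bullet,\qquad \pi_\bullet K_\bullet\le(1+t)\pi_\circ .
\]

Let $A_j$ and $B_j$ be the probabilities that $H(o)\ge j$, given that $o$ is white and black respectively. A union bound gives $B_{j+1}\le(1+t)A_j$. At white vertices the offspring are Poisson, so Jensen's inequality gives $A_{j+1}\le1-e^{-(1+t)B_j}$. Since $1-e^{-y}\le y/(1+y/2)$, we obtain
\[
\frac1{A_{j+2}}\ge\frac1{(1+3t)A_j}+\frac12 .
\]
Hence $1/A_{2k}\ge\frac k2e^{-3}$, which proves \eqref{height}.

\emph{Step 3: rigidity on the PWIT.} Let $\sigma$ be as in Step 1, with $\mathrm{cost}(\sigma)\le\ell+\eps$. Put $m=2k+1$ and $g=\min(H,m)$. By \eqref{mtp} and the equality of in-degrees and out-degrees, the sum of $g(v)-g(o)$ over the edges $ov$ of $\sigma\triangle M$ directed out of $o$ has mean zero.

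A cheap edge contributes at least $1$ to this sum if $H(o)<m$, and $0$ otherwise. Any other edge contributes at least $-m$, and by \eqref{excess} the mean number of such edges is at most $\eps/t$. Therefore the mean out-degree of $o$ in $\sigma\triangle M$ is at most
\[
b\,\P(H(o)\ge m)+(m+1)\eps/t\le C/k+Ck^2\eps .
\]
Choosing $k=\lceil\eps^{-1/3}\rceil$ bounds it by $C\eps^{1/3}$.

\emph{Step 4: finite graphs.} Suppose that, along a subsequence and with probability bounded below, there is $\sigma_n\in\cS_n$ with $\xi(\sigma_n)\le L_n+\eps n$ and $|\sigma_n\setminus\sigma^*|\ge\delta n$. By \eqref{ell} we may also require $L_n\le(\ell+o(1))n$. Condition on this event, root $(K_n,\xi,\sigma_n,\sigma^*)$ at a uniform vertex, and pass to a subsequential local weak limit.

The empirical distribution of the weighted neighbourhoods in $K_n$ converges in probability, so the limiting weighted tree is still the PWIT. The mean number of marked edges at the root which are longer than $A$ is $O(1/A)$, so no marked edge is lost in the limit. We obtain jointly invariant $b$-regular subgraphs $\sigma$ and $\sigma^*$, each of cost at most $\ell+\eps$ by Fatou's lemma. The mean degree of $o$ in $\sigma\setminus\sigma^*$ is at least $2\delta$.

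Now sample the messages and colours conditionally independently of $(\sigma,\sigma^*)$, given the weighted tree. Both conditional laws commute with moving the root across an edge, so the joint marking is invariant. Step 3, applied to $\sigma$ and to $\sigma^*$, gives $\delta\le C\eps^{1/3}$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:dist}.}
Since $|\sigma\setminus\sigma'|\le|\sigma\setminus\sigma^*|+|\sigma'\setminus\sigma^*|$, it is enough to prove the upper bound for $\sigma\setminus\sigma^*$ and the lower bound for $\sigma\setminus\sigma'$. The upper bound follows from \eqref{conc} and Proposition \ref{prop:rigid} with $\eps=3aT^3$.

For the lower bound, let $x_e=\langle\1_{e\in\sigma}\rangle$. Then $\partial x_e/\partial\xi_e=-x_e(1-x_e)/T$. Let $\bar x$ be the mean of $x_e$ when $\xi_e$ is set equal to $0$. By symmetry it does not depend on $e$, and $\E x_e=b/(n-1)$. Integrating by parts against the exponential density gives
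\[
\E\big\langle|\sigma\setminus\sigma'|\big\rangle=\sum_e\E\,x_e(1-x_e)=\binom n2\frac Tn\Big(\bar x-\frac b{n-1}\Big).
\]
It remains to bound $\bar x$ from below. By Theorem \ref{thm:count}, w.h.p.\ $\sum_ex_e\xi_e\le(\ell+1)n$. Put $A=4(\ell+1)$. Since $\sum_ex_e=bn/2$, w.h.p.\ $\sum_ex_e\1_{\xi_e\le A}\ge n/4$. As $x_e$ is decreasing in $\xi_e$, the mean of this sum is at most $nA\bar x/2$. Hence $\bar x\ge(1-o(1))/(2A)$, which completes the proof. \qed

\end{document}
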